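# The tautological ring does not inject into cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cycle class map $R^*(\overline{\mathcal M}_{g,n})\to H^*(\overline{\mathcal M}_{g,n})$ is not injective in general. The homologically trivial class on $\overline{\mathcal M}_{2,14}$ found by Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt is nonzero in the Chow ring, even modulo algebraic equivalence. The proof rests on a formula of Gross–Zagier type. To each level one cusp eigenform of weight $2k\equiv2\pmod 4$ we attach a homologically trivial boundary cycle, and we express its height through the central derivative of the $L$-function.

## 1. Introduction

Chow groups and cohomology have rational coefficients, or real coefficients where indicated. Extension of the ground field is injective on these Chow groups.

### Previous results

A folklore conjecture asserts that the tautological subring $R^*(\overline{\mathcal M}_{g,n})$ of the Chow ring injects into cohomology; see [CK+, §1.1]. It holds in genus zero (Keel [Ke]) and genus one (Petersen [P1]). It also holds for finitely many further pairs, including $g=2$, $n\le 9$ (Canning–Larson [CL]).

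Recently [CK+] constructed an explicit combination $\mathsf Q$ of codimension 9 boundary strata of $\overline{\mathcal M}_{2,14}$. It vanishes in cohomology but does not lie in the span of Pixton's relations. They ask whether it vanishes in Chow [CK+, Question 1.5], and show that its nonvanishing would follow from a 1993 conjecture of Harder [Ha]. They also mention two unverified machine-generated arguments at the prime 19, which we do not use. The counterexample to Pixton's conjecture announced in [O] vanishes in both Chow and cohomology, so it does not bear on injectivity.

### New results

**Theorem A.** *The class $\mathsf Q\in R^9(\overline{\mathcal M}_{2,14})$ is nonzero, even modulo algebraic equivalence.*

By [CK+, Theorem 1.7(ii)], the nonvanishing of $\mathsf Q$ implies the following.

**Corollary.** *The map $R^*(\overline{\mathcal M}_{g,n})\to H^*(\overline{\mathcal M}_{g,n})$ is not injective when $g\ge2$ and $g+n\ge16$.*

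In particular $R^*(\overline{\mathcal M}_{2,14})$ is not Gorenstein. This disproves the Chow part of Canning's conjecture [C] that the tautological rings are Gorenstein for $2g+n<24$.

Throughout, $k\ge9$ is odd. An *eigenform* is a normalized cuspidal Hecke eigenform of weight $2k$ for $SL_2(\mathbb Z)$. The functional equation gives $L(f,k)=0$.

**Theorem B.** *For each eigenform $f$ there is a homologically trivial class $T_f\in R^k(\overline{\mathcal M}_{2,2k-4})_{\mathbb R}$, which is a combination of strata with all vertices of genus zero. The classes $T_f$ with $L'(f,k)\ne0$ are linearly independent in the Chow group. For every $k$ there is at least one such $f$.*

Both theorems come from a height formula on a compactified fibre power of the universal abelian surface. Write $(f,h)=\int f\bar h\,y^{2k-2}dx\,dy$, integrated over the standard fundamental domain.

**Theorem C.** *The toric boundary cycles $Z_f$ of §4 are homologically trivial, and their Beilinson–Bloch heights are*
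$$\langle Z_h,Z_f\rangle=-\frac{3\cdot 2^{4k-4}}{\pi k}\,\frac{L'(f,k)}{L(f,k+1)}\,(f,h).$$

Theorems B and C do not depend on [CK+], and Theorem B alone disproves the folklore conjecture. We do not prove that the Abel–Jacobi invariant of $\mathsf Q$ is nonzero.

### Method

Our setting resembles that of Kiem [Ki], who lets the marked points collide. After blowdowns, the interior of the moduli space becomes a fibre power, governed by modular forms, and the deepest boundary is built from tori. In genus one Kiem adds the contributions of these two pieces.

We make two analogous pieces interact in genus two. An Eisenstein series on the fibre power has a residue along the toric boundary, and this residue is $Z_f$. The squaring map of the torus shows that only the second part of the constant term contributes to the height.

The idea that this constant term should govern a mixed motive is Harder's [Ha]. The use of squaring is modelled on Tate's construction of canonical heights.

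## 2. The fibre power and its boundary

Put $a=k-2$. Let $\mathcal X$ be the $a$-fold fibre power of the universal abelian surface over $\mathcal A_2$. It has relative dimension $2k-1$ over $\mathbb Z$. The orbifold $X=\mathcal X(\mathbb C)$ is the quotient of $\mathfrak H_2\times(\mathbb C^2)^a$ by $Sp_4(\mathbb Z)\ltimes\mathbb Z^{4a}$. We write
$$w=(\Omega,z_1,\dots,z_a),\qquad u=\operatorname{Im}w=(Y,y_1,\dots,y_a),\qquad Y[v]=v^tYv.$$

Let $\Lambda=\operatorname{Sym}_2(\mathbb Z)\oplus(\mathbb Z^2)^a$, and let $\mathbb T$ be the split torus with $\mathbb T(\mathbb C)=\Lambda_{\mathbb C}/\Lambda$. Its compact subtorus is $\mathbb S=\Lambda_{\mathbb R}/\Lambda$. The group $G=GL_2(\mathbb Z)\ltimes(\mathbb Z^2)^a$ acts faithfully on $\Lambda$ by
$$(\Omega,z_j)\mapsto(A\Omega A^t,\ A(z_j+\Omega m_j)).$$

Choose a smooth $G$-admissible fan $\Sigma$ on the rational closure of $\{Y>0\}$. Call a cone *interior* if it meets $\{Y>0\}$. After two barycentric subdivisions, the rays of each cone lie in distinct $G$-orbits, and these orbits determine the cone up to $G$.

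We use the following properties of the associated toroidal compactification $\overline{\mathcal X}$ ([FC, IV.5 and VI.1]; see also [La]). Put $\overline X=\overline{\mathcal X}(\mathbb C)$ and $\mu(Y)=\min_{0\ne m\in\mathbb Z^2}Y[m]$.

**(T1)** The stack $\overline{\mathcal X}$ is Deligne–Mumford, smooth and proper over $\mathbb Z$. Its boundary is a relative normal crossings divisor, with components $D_\rho$ indexed by the $G$-orbits of rays.

**(T2)** For $t\ge2$, let $\widetilde N_t$ be the interior of the closure of $\{Y>0,\ \mu(Y)>t\}$ in $\mathbb T_\Sigma(\mathbb C)$. Then $N_t=G\backslash\widetilde N_t$ is open in $\overline X$. The $N_t$ are the preimages of a neighbourhood basis of the zero-dimensional cusp of the Satake compactification $\mathcal A_2^*$. The fibre $B$ over that cusp is the union of the images of the orbit closures $V(\sigma)$, for $\sigma$ interior.

**(T3)** For $\sigma$ interior, $V(\sigma)$ is a smooth proper toric scheme over $\mathbb Z$. The completion of $\widetilde N_t\to\overline X$ along $V(\sigma)$ is defined and formally étale over $\mathbb Z$, and respects the boundary. In particular, $L_\rho=\mathcal O(D_\rho)$ pulls back to the restriction to $V(\sigma)$ of the corresponding toric line bundle on $\mathbb T_\Sigma$, over $\mathbb Z$.

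Put $N=N_3$. Since $G$ normalizes $\mathbb S$, it makes sense to average over $\mathbb S$ on $N_t$. The map $\phi(w)=2w$ extends to $\mathbb T_\Sigma$. It induces finite maps $N_t\to N_{2t}$ of degree $2^{2k-1}$, with $\phi^*D_\rho=2D_\rho$.

For an interior cone $\sigma$ of dimension $k$, put $V_\sigma=\bigcap_{\rho\subset\sigma}D_\rho$. This intersection is transverse, and $V(\sigma)\to V_\sigma$ has degree $|G_\sigma|$. A *toric cycle* is a real combination of the $V_\sigma$. Since $B$ is finitely covered by toric varieties, toric cycles span $CH_{k-1}(B)_{\mathbb R}$. Each toric cycle $W$ has a class $[W]_N\in H^{2k}_c(N,\mathbb R)$.

### Growth conditions

In a chart with boundary $q_1\cdots q_e=0$, put $\ell=\sum_{j\le e}|\log|q_j||$. Consider the coefficients of a form on $X$ in the logarithmic frame, together with all their derivatives along logarithmic vector fields. The form is *moderate* if each of these is $O(\ell^m)$ for some $m$. It is *rapidly decreasing* if each is $O(\ell^{-m})$ for all $m$.

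Smooth forms on $\overline X$ are moderate. Stokes' theorem holds without boundary terms for the product of a moderate form and a rapidly decreasing one.

Each chart lies over finitely many Siegel sets, on which $\ell\asymp\operatorname{tr}Y$. The change between logarithmic and invariant frames is moderate. So rapid decrease on Siegel sets, with all derivatives, implies rapid decrease in the present sense.

**Lemma 2.1.** *Let $\omega$ be closed and rapidly decreasing, with support relatively compact in $N$. Then $\omega=\omega_c+d\beta$, where $\omega_c$ has compact support in $N\cap X$, and $\beta$ is rapidly decreasing with support relatively compact in $N$.*

*Proof.* At a boundary point, integration along the flow $q_1\mapsto e^{-s}q_1$, $s\ge0$, is a contracting homotopy on rapidly decreasing forms. These forms therefore give a fine resolution of $j_!\mathbb R$, where $j:N\cap X\to N$ is the inclusion. Take cohomology with compact supports. ∎

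## 3. Heights

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The $dd^c$-lemma holds on $\overline X$, since $\overline X$ is dominated by a smooth projective variety.

Let $\widehat M_1,\dots,\widehat M_m$ be hermitian line bundles, and let $\mathcal V\subset\overline{\mathcal X}$ be integral and closed, of absolute dimension $m$. There is an arithmetic intersection number $(\widehat M_1\cdots\widehat M_m|\mathcal V)$ [BGS]. On a stack it is defined by passing to a generically finite projective cover and dividing by the degree.

This number is symmetric and multilinear, and it satisfies the projection formula. If $\mathcal V$ lies over a prime $p$, it is $\log p$ times the geometric degree. For a nonzero rational section $s$ of $M_1|_{\mathcal V}$,
$$(\widehat M_1\cdots\widehat M_m|\mathcal V)=(\widehat M_2\cdots\widehat M_m|\operatorname{div}s)-\int_{\mathcal V(\mathbb C)}\log\|s\|\,c_1(\widehat M_2)\cdots c_1(\widehat M_m).\tag{3.1}$$

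Let $W=\sum n_\sigma V_\sigma$ be a toric cycle that is homologically trivial in $\overline X$. Choose smooth conjugation-invariant metrics on the $L_\rho$, and put
$$\widehat P_W=\sum_\sigma n_\sigma\prod_{\rho\subset\sigma}\widehat L_\rho,\qquad \theta_W=\sum_\sigma n_\sigma\prod_{\rho\subset\sigma}c_1(\widehat L_\rho).$$
Choose a smooth real form $\eta_W$ with $dd^c\eta_W=\theta_W$. For a $(k-1)$-cycle $Z$ on $\overline{\mathcal X}_{\mathbb Q}$ with closure $\mathcal Z$, define
$$\langle W,Z\rangle=(\widehat P_W|\mathcal Z)-\tfrac12\int_Z\eta_W.\tag{3.2}$$
Extend this to cycles over $\overline{\mathbb Q}$ by averaging over Galois conjugates. For homologically trivial $Z$ it is the Beilinson–Bloch pairing. We need only the following properties.

**Lemma 3.1.**

1. *$\langle W,Z\rangle$ depends only on the rational equivalence class of $Z$.*
2. *If $Z$ is homologically trivial, $\langle W,Z\rangle$ is independent of the metrics and of $\eta_W$.*
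3. *The pairing is symmetric on homologically trivial toric cycles.*
4. *Let $C$ be a smooth projective curve over $\overline{\mathbb Q}$. Let $\Gamma$ be a $k$-cycle on $C\times\overline{\mathcal X}_{\overline{\mathbb Q}}$ with $\Gamma^*W=0$ in $\operatorname{Pic}(C)_{\mathbb R}$. Then $\langle W,\Gamma_*D\rangle=0$ for every divisor $D$ of degree zero.*

*Proof.* For $\mathcal V$ of dimension $k+j$, put
$$H(\widehat M_1\cdots\widehat M_j|\mathcal V)=(\widehat P_W\widehat M_1\cdots\widehat M_j|\mathcal V)-\tfrac12\int_{\mathcal V(\mathbb C)}\eta_W\,c_1(\widehat M_1)\cdots c_1(\widehat M_j).$$
By (3.1) and the Poincaré–Lelong formula,
$$H(\widehat M_1\cdots\widehat M_j|\mathcal V)=H(\widehat M_2\cdots\widehat M_j|\operatorname{div}s).\tag{3.3}$$

(1) Taking $j=1$ and $\widehat M_1$ trivial shows that $H$ vanishes on the divisor of a rational function. Vertical components contribute nothing. Indeed, by (T1) and smooth proper base change [BE], $W$ is homologically trivial in every geometric fibre.

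(2) A change of metrics adds $\frac12\int_Z\gamma$ to $(\widehat P_W|\mathcal Z)$ and $dd^c\gamma$ to $\theta_W$, for some smooth form $\gamma$. Moreover $\int_Z\eta=0$ whenever $dd^c\eta=0$, because the current $\delta_Z$ is $dd^c$-exact.

(3) Applying (3.3) to the canonical sections of the $L_\rho$ gives
$$\langle W,W'\rangle=(\widehat P_W\widehat P_{W'}|\overline{\mathcal X})-\tfrac12\int\eta_W\wedge dd^c\eta_{W'},$$
which is symmetric.

(4) The function $x\mapsto\langle W,\Gamma_*x\rangle$ is a Weil height on $C$ for the class $\Gamma^*W$. To see this, take a component of $\Gamma$ dominating $C$; the other components contribute zero to both. Replace it by a generically finite projective cover, and flatten it over an arithmetic model of $C$. The Deligne pairing of $k$ of the $\widehat L_\rho$ is then a continuously metrized line bundle on this model [Mo]. Its height at $x$ is the intersection number on the fibre over $x$. The integrals of $\eta_W$ over the fibres are bounded.

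Since $\Gamma^*W=0$, this Weil height is bounded. Every element of $\operatorname{Pic}^0(C)$ is a difference of two effective divisors of degree $g(C)$. So $D\mapsto\langle W,\Gamma_*D\rangle$ is a bounded homomorphism to $\mathbb R$, hence zero. ∎

## 4. The cycle attached to a cusp form

Put $r=\sqrt{\det Y}$. Let $\tau\in\mathfrak H$ be defined by $Y[v_\tau]=0$, where $v_\tau=(\tau,1)^t$. Thus
$$Y=\frac r{\operatorname{Im}\tau}\begin{pmatrix}1&-\operatorname{Re}\tau\\-\operatorname{Re}\tau&|\tau|^2\end{pmatrix},\qquad v_\tau^tY=ir\,(1,-\tau).$$
Write $z_j=b_j'+\Omega b_j$ with $b_j,b'_j$ real, so that $b_j=Y^{-1}y_j$. Put $\zeta_j=dz_j-d\Omega\,b_j=db_j'+\Omega\,db_j$. For $v,v'\in\mathbb C^2$ define the $(k-1,k-1)$-form
$$\Psi(v,v')=\big(i\,d\Omega[v]\wedge d\overline\Omega[v']\big)\wedge\bigwedge_{j=1}^a\big(i\,v^t\zeta_j\wedge v'^t\bar\zeta_j\big).$$
It has bidegree $(k,k)$ in $(v,v')$, and it is invariant under translations of the $b_j,b'_j$. Also $\overline{\Psi(v,v')}=\Psi(\bar v',\bar v)$. If $\gamma\in Sp_4(\mathbb R)$ has automorphy factor $J=C\Omega+D$, then
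$$\gamma^*\Psi(v,v')=\Psi(J^{-1}v,\bar J^{-1}v').\tag{4.1}$$

For a holomorphic function $f$ on $\mathfrak H$, put
$$\psi_f=r^{1-k}f(\tau)\,\Psi(v_\tau,v_\tau),\qquad g_f=\psi_f+\overline{\psi_f}.$$
Let $f$ be an eigenform. By (4.1), $SL_2(\mathbb Z)$ fixes $\psi_f$. The matrix $\operatorname{diag}(-1,1)$ exchanges $\psi_f$ and $\overline{\psi_f}$, because $f$ has real coefficients. So $g_f$ is $G$-invariant.

The coefficients of $g_f$ in the frame $dw_I\wedge d\bar w_J$ depend only on $u$, and are homogeneous of degree $1-k$. Hence
$$\phi^*g_f=2^{k-1}g_f,\qquad \phi^*r=2r.\tag{4.2}$$

**Lemma 4.1.** *We have $dg_f=0$ and $\partial\bar\partial(r^\lambda g_f)=\lambda(\lambda-1)r^{\lambda-2}\,\partial r\wedge\bar\partial r\wedge g_f$.*

*Proof.* Write $v=v_\tau$ and $\xi_j=b_{j1}-\tau b_{j2}$. We have $d\Omega=2i\,\partial Y$ and $\zeta_j=2iY\partial b_j$. Differentiating $Y[v]=0$ gives $dY[v]=-2ir\,d\tau$. Therefore
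$$d\Omega[v]=4r\,\partial\tau,\qquad v^t\zeta_j=-2r(\partial b_{j1}-\tau\,\partial b_{j2}).$$
So $\psi_f$ is a constant multiple of $\psi'\wedge\psi''$, where
$$\psi'=f(\tau)\,\partial\tau\wedge\bigwedge_j\partial\xi_j,\qquad \psi''=d\overline\Omega[v]\wedge\bigwedge_j v^t\bar\zeta_j.$$
Clearly $\partial\psi'=0$. Modulo $\partial\tau$ and the $\partial\xi_j$, we have $\partial v\equiv0$ and $\partial b_j\equiv v\,\partial b_{j2}$. Thus $\partial(v^t\bar\zeta_j)\equiv d\overline\Omega[v]\wedge\partial b_{j2}$, and so $\partial\psi''\equiv0$. This proves $\partial\psi_f=0$. Exchanging the roles of $\partial$ and $\bar\partial$ gives $\bar\partial\psi_f=0$.

It remains to show that $\partial\bar\partial r\wedge\psi_f=0$. By equivariance under $GL_2^+(\mathbb R)$ we may take $Y=1$. The quadratic term of $\sqrt{\det(1+H)}$ is $-\frac18H[v]H[\bar v]$. So $\partial\bar\partial r$ is a combination of $d\Omega[v]\wedge d\overline\Omega[\bar v]$ and $d\Omega[\bar v]\wedge d\overline\Omega[v]$. Both have zero product with $\Psi(v,v)$. ∎

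### Passing to the boundary

The function $\nu(Y)=(\sum_{m\ne0}Y[m]^{-2})^{-1/2}$ is smooth, $G$-invariant and homogeneous of degree one. It satisfies $\nu\le\mu$ and $\nu\asymp\mu$. Fix a smooth function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_t=\chi(\nu/t)$, so that $\phi^*\chi_{2t}=\chi_t$.

For reduced $Y$ we have $\operatorname{Im}\tau=r/Y_{11}\asymp(\operatorname{tr}Y/\nu)^{1/2}$. Since $f$ is cuspidal, $r^\lambda g_f$ is moderate on $N$, and rapidly decreasing at the boundary points of $N\smallsetminus B$. By Lemma 4.1, the forms
$$\omega_{f,t}=dd^c(\chi_t\,r\,g_f),\qquad \omega^-_{f,t}=dd^c(\chi_t\,g_f)$$
are supported in $\{t\le\nu\le2t\}$. For $t>3$ they are therefore rapidly decreasing, with support relatively compact in $N$.

**Lemma 4.2.** *As $t\to\infty$, the forms $\omega_{f,t}$ converge as currents to $\delta_{Z_f}$, for a toric cycle $Z_f$. The forms $\omega^-_{f,t}$ and $d\chi_t\wedge g_f$ converge to zero.*

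*Proof.* By homogeneity, each of $\omega_{f,t}$, $t\,\omega^-_{f,t}$ and $d\chi_t\wedge g_f$ has the shape
$$\beta_t=t^{-k}\sum_{I,J}\beta_{IJ}(u/t)\,dw_I\wedge d\bar w_J.$$
Here $|I|+|J|=2k$ in the first two cases, and $|I|+|J|=2k-1$ in the third. The $\beta_{IJ}$ are supported in $\{1\le\nu\le2\}$. On each closed cone of $\Sigma$ they are continuous and $O((1+|u|)^{-m})$ for all $m$.

Let $\eta$ be a smooth test form. Split $\int\beta_t\wedge\eta$ according to the finitely many orbits of maximal cones. In coordinates $q_j=e^{2\pi iw_j}$ adapted to such a cone, the domain of integration is the polydisc $|q_j|\le1$. Since $dq_j=2\pi iq_j\,dw_j$, the coefficient of $\eta$ complementary to $dw_I\wedge d\bar w_J$ is
$$O\Big(\exp\big(-2\pi\textstyle\sum_{j\notin I\cap J}u_j\big)\Big).$$
Substitute $u_j\mapsto tu_j$ for $j\in I\cap J$. This shows that the $(I,J)$ term is $O(t^{|I\cap J|-k})$. So it tends to zero unless $I=J$ and $|I|=k$.

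In that case, let $\sigma$ be the face indexed by $I$. By dominated convergence, the term tends to $m_\sigma\int\eta$, integrated over the part of $V(\sigma)$ in the polydisc. Here $m_\sigma$ is the integral of $\beta_1$ over the part $\{u\in\sigma\}$ of the $k$-dimensional subtorus spanned by $\sigma$. It depends only on the $G$-orbit of $\sigma$, and vanishes unless $\sigma$ is interior.

Summing over the maximal cones gives $\beta_t\to\sum_\sigma m_\sigma\delta_{V_\sigma}$ in the first two cases, and $\beta_t\to0$ in the third. ∎

The difference $\omega_{f,t}-\omega_{f,t'}$ is $dd^c$ of a rapidly decreasing form with support relatively compact in $N$. Hence $\int\omega_{f,t}\wedge\eta=\int_{Z_f}\eta$ for every closed form $\eta$ on $N$. By Poincaré duality, applying Lemma 2.1 to $\omega_{f,t}$ yields
$$\text{a closed form }\omega_{f,c}\text{ with compact support in }N\cap X\text{ that represents }[Z_f]_N.\tag{4.3}$$

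**Lemma 4.3.** *Let $f,h$ be eigenforms. Let $\theta$ be a smooth closed form with compact support in $N$ that represents $[Z_h]_N$. Then*
$$\lim_{t\to\infty}\int\theta\wedge(1-\chi_t)g_f=\frac{2^{4k-4}}{\pi}\,(f,h).$$

*Proof.* Write $\theta=\omega_{h,c}+d\beta$, with $\beta$ smooth and compactly supported in $N$. The contribution of $d\beta$ is $\pm\int\beta\wedge d\chi_t\wedge g_f$, which tends to zero by Lemma 4.2. So the limit is $\int\omega_{h,c}\wedge g_f$. Since $g_f$ is closed and moderate, this equals
$$\int\omega_{h,t}\wedge g_f=\int dd^c(\chi_tr)\wedge g_h\wedge g_f$$
for any fixed $t>3$. With $v=v_\tau$,
$$g_h\wedge g_f=2\operatorname{Re}(f\bar h)\,r^{2-2k}\,\Psi(v,v)\wedge\Psi(\bar v,\bar v).$$
This form is divisible by $\partial\tau$, $\partial\bar\tau$, $\bar\partial\tau$ and $\bar\partial\bar\tau$. We may therefore replace $dd^c(\chi_tr)$ by $\frac i{2\pi}(\chi_tr)''\,\partial r\wedge\bar\partial r$, where primes denote $r$-derivatives at fixed $\tau$.

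Let $d\tau_{\rm hyp}$ be the hyperbolic measure, and let
$$\mathrm{vol}=r^{-6}\,d(\operatorname{Re}\Omega)\,dY\,db'\,db,\qquad dY=2r^2\,dr\,d\tau_{\rm hyp},$$
be the invariant volume form. We claim that
$$i\,\partial r\wedge\bar\partial r\wedge\Psi(v,v)\wedge\Psi(\bar v,\bar v)=2^{4k-3}\,r^{2k+2}(\operatorname{Im}\tau)^{2k}\,\mathrm{vol}.$$
By (4.1) it suffices to check this at $\Omega=i$, $z=0$. There the covectors $\partial r$, $d\Omega[v]$, $d\Omega[\bar v]$, $v^tdz_j$, $\bar v^tdz_j$ have determinant of absolute value $2^{k-1}$. Each $i\,dw_j\wedge d\bar w_j$ contributes a factor $2$. Reordering contributes $(-1)^{k-1}=1$. This proves the claim.

The powers of $r$ now cancel, and $\int_0^\infty(\chi_tr)''\,dr=1$. Dividing by $-1$ and by $\operatorname{diag}(-1,1)$ in $GL_2(\mathbb Z)$ contributes $\frac14$. The integral is therefore $\frac1{2\pi}\cdot2\cdot2^{4k-3}\cdot2\cdot\frac14\,(f,h)$. ∎

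## 5. The Eisenstein series

Consider forms that are polynomial in $d\Omega,d\overline\Omega,\zeta_j,\bar\zeta_j$, with coefficients depending only on $\Omega$. Pulling back to $\Omega=i$ identifies them with $U(2)$-equivariant vector-valued functions on $Sp_4(\mathbb R)$.

Let $P$ be the Siegel parabolic, with Levi elements $m(A)=\operatorname{diag}(A,A^{-t})$. Let $\pi_f$ be the unitary cuspidal representation of $GL_2$ generated by $f$. Let $\mathcal I(s)$ be the space of $U(2)$-finite, everywhere unramified vectors in the normalized induction of $\pi_f|\det|^s$. By (4.1), $g_f$ scales like $|\det A|$ along the centre of the Levi. So the components of $r^{s+1/2}g_f$ are standard sections of $\mathcal I(s)$.

For a standard section $\Phi_s$, put
$$E(\Phi_s)=\sum_{\gamma\in P(\mathbb Z)\backslash Sp_4(\mathbb Z)}\gamma^*\Phi_s.$$
We use the following facts from Langlands' theory [MW, I.2.12, II.1.7, IV.1]; for this group see [Kim].

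**(E1)** The series converges for $\operatorname{Re}s>3/2$ and continues meromorphically. It is holomorphic wherever its constant terms are.

**(E2)** Its constant terms along the Klingen and Borel subgroups vanish. Its constant term along $P$ is
$$E_P=\Phi_s+\frac{L(f,s+k-\frac12)\,\zeta(2s)}{L(f,s+k+\frac12)\,\zeta(2s+1)}\,M_\infty(s)\Phi_s,$$
where
$$M_\infty(s)\Phi_s=\int_{\operatorname{Sym}_2(\mathbb R)}n(\mathsf x)^*\iota^*\Phi_s\,d\mathsf x.$$
Here $n(\mathsf x)\Omega=\Omega+\mathsf x$ and $\iota\Omega=-\Omega^{-1}$. The operator $M_\infty(s):\mathcal I(s)\to\mathcal I(-s)$ is holomorphic for $\operatorname{Re}s>0$, because $\pi_{f,\infty}$ is tempered.

**(E3)** Since the other constant terms vanish, $E-E_P$ is rapidly decreasing on Siegel sets, with all its derivatives.

The zero $L(f,k)=0$ cancels the pole of $\zeta(2s)$. Also $L(f,k+1)\neq0$, since the Euler product converges there. So all these Eisenstein series are holomorphic at $s=\frac12$.

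**Lemma 5.1.** *We have $M_\infty(s)(r^{s+1/2}g_f)=-I(s)\,r^{1/2-s}g_f$, where*
$$I(s)=\frac{2\pi}{s+k-\frac12}\int_0^\pi\sin^{2s-1}\varphi\,d\varphi.$$

*Proof.* We may assume that $\operatorname{Re}s$ is large.

*Step 1: the operator acts by a scalar.* At $\Omega=i$, the forms $\Psi(v,v')$ span a quotient $\mathcal W$ of $\operatorname{Sym}^k\otimes\overline{\operatorname{Sym}^k}$. Its $SO(2)$-weights lie in $[-2k,2k]$. The extreme weight spaces are spanned by $\Psi_0=\Psi(v_i,v_i)$ and by $\overline{\Psi}_0$. The weights of $\pi_{f,\infty}$ are $\pm2k,\pm(2k+2),\dots$, each occurring once. So $(\pi_{f,\infty}\otimes\mathcal W)^{O(2)}$ is a line. By Frobenius reciprocity,
$$M_\infty(s)(r^{s+1/2}g_f)=c_\infty(s)\,r^{1/2-s}g_f\tag{5.1}$$
for some scalar $c_\infty(s)$.

*Step 2: an integral.* Let $F$ be holomorphic on $\mathfrak H$, with $|F|(\operatorname{Im}\tau)^k$ bounded. We compute the $\Psi_0$-component of $M_\infty(s)(r^{s+1/2}g_F)$ at $\Omega=i$.

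Averaging over $SO(2)$ reduces the integral to diagonal $\mathsf x$, with measure $\frac\pi2|x_1-x_2|\,dx_1dx_2$. By comparison of weights, it also removes the contribution of $\overline{\psi_F}$. For the same reason it replaces $F$ by the lowest term $F(i)\big(2i/(\tau+i)\big)^{2k}$ of its Taylor expansion in the disc.

Put $x_j=\cot\varphi_j$ with $0<\varphi_j<\pi$. Put $\lambda_j=\sin\varphi_j$ and $\varphi_\pm=(\varphi_1\pm\varphi_2)/2$. For $\Omega=\mathsf x+i$, the point $-\Omega^{-1}$ has $r=\lambda_1\lambda_2$ and $\tau=i\lambda_2/\lambda_1$. Moreover
$$\frac{2i}{\tau+i}\,\Omega^{-1}v_\tau=\frac{2\lambda_1\lambda_2}{\lambda_1+\lambda_2}\,\big(ie^{-i\varphi_1},\,e^{-i\varphi_2}\big)^t.$$
In the basis $v_i,\bar v_i$, the $v_i$-coordinate of this vector is $e^{-i\varphi_+}\lambda_1\lambda_2/\sin\varphi_+$. Replacing $\Omega^{-1}$ by $\overline\Omega^{-1}$ conjugates this coordinate. By (4.1), the required component is $F(i)$ times
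$$\iint\frac{(\lambda_1\lambda_2)^{s+k+3/2}}{\sin^{2k}\varphi_+}\cdot\frac{\pi\,|\sin2\varphi_-|}{(\lambda_1\lambda_2)^3}\,d\varphi_+d\varphi_-.$$
Substitute $\lambda_1\lambda_2=\sin^2\varphi_+-\sin^2\varphi_-=x\sin^2\varphi_+$. The integral becomes
$$2\pi\int_0^1x^{s+k-3/2}\,dx\int_0^\pi\sin^{2s-1}\varphi_+\,d\varphi_+=I(s).$$

*Step 3: the sign.* For $A\in SL_2(\mathbb R)$ we have $m(A)^*g_F=g_{F|A^{-t}}$ and $\iota\,m(A)=m(A^{-t})\,\iota$. Pull (5.1) back by $m(A)$ and take the $\Psi_0$-component at $\Omega=i$. This gives
$$I(s)\,(f|A)(i)=c_\infty(s)\,(f|A^{-t})(i).$$
Now $A^{-t}=SAS^{-1}$ with $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and $f|S=f$. Hence $(f|A^{-t})(i)=(-1)^k(f|A)(i)$. Choosing $A$ with $(f|A)(i)\ne0$ gives $c_\infty(s)=-I(s)$. ∎

**Proposition 5.2.** *Put*
$$c_f=-\frac{6\,L'(f,k)}{k\,L(f,k+1)}.$$
*For $t>3$ there is a rapidly decreasing form $R_t$ on $X$ such that*
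$$dd^cR_t=-\omega_{f,t}-c_f\,\omega^-_{f,t},$$
*and whose $\mathbb S$-average on $N$ is $(1-\chi_t)(r+c_f)\,g_f$. In particular, $Z_f$ is homologically trivial in $\overline X$.*

*Proof.* Let $E$ be the value of $E(r^{s+1/2}g_f)$ at $s=\frac12$. We have $I(\frac12)=2\pi^2/k$, and $L(f,s+k-\frac12)\zeta(2s)\to\frac12L'(f,k)$. So (E2) and Lemma 5.1 give $E_P=(r+c_f)g_f$.

By Lemma 4.1,
$$\partial\bar\partial E(r^{s+1/2}g_f)=(s^2-\tfrac14)\,E\big(r^{s+1/2}\,\partial\log r\wedge\bar\partial\log r\wedge g_f\big).$$
The forms $\partial\log r$ and $\bar\partial\log r$ are $P(\mathbb R)$-invariant. So the series on the right is again built from standard sections of $\mathcal I(s)$, and it is holomorphic at $\frac12$. Hence $dd^cE=0$.

Put $R_t=E-\chi_tE_P$, extending the second term by zero outside $N$. Near $B$ we have $R_t=E-E_P$, which is rapidly decreasing by (E3). At the other boundary points $E_P$ is rapidly decreasing, and hence so is $E$.

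The form $E$ is invariant under real translations of the $z_j$, so its $\mathbb S$-average is $E_P$. This gives the average of $R_t$. Finally, $\delta_{Z_f}=-\lim dd^cR_t$ by Lemma 4.2, so $Z_f$ pairs to zero with all closed forms. ∎

## 6. The height formula

Theorem C is the case $W=Z_h$ of the following statement.

**Theorem 6.1.** *Let $W$ be a toric cycle with $[W]_N=[Z_h]_N$. Then*
$$\langle W,Z_f\rangle=\frac{c_f}2\cdot\frac{2^{4k-4}}\pi\,(f,h).$$

*Proof.* The cycle $W$ is homologically trivial in $\overline X$ because $Z_h$ is. We compute (3.2) with two systems of metrics.

*The metrics.* Start with metrics on the $L_\rho$ for which the canonical section has $\|1\|=1$ outside a small neighbourhood of $D_\rho$. Average $\log\|1\|$ over $\mathbb S$ on $N_2$. Patch with the original metric by a partition of unity in $N_2\smallsetminus N$. This gives the first system, which is $\mathbb S$-invariant on $N$.

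For the second system, patch $\frac12\phi^*\log\|1\|$ in the same way. This defines smooth metrics because $\phi^*D_\rho=2D_\rho$. Write $\widehat P,\theta$ and $\widehat P',\theta'$ for the data attached to $W$ by the two systems.

For interior $\sigma$ we have $\bigcap_{\rho\subset\sigma}D_\rho\subset B$. So, if the initial neighbourhoods are small enough, $\theta$ and $\theta'$ have compact support in $N_6$. Both are $\mathbb S$-invariant, both represent $[W]_N$, and $\theta'=2^{-k}\phi^*\theta$ on $N$.

*The archimedean term.* For $e=0,1$, put
$$J^e_t=\int\theta\wedge(1-\chi_t)\,r^eg_f.$$
Let $dd^c\eta=\theta$. By Lemma 4.2, Proposition 5.2 and Stokes' theorem,
$$-\int_{Z_f}\eta=\lim_t\int\eta\wedge dd^cR_t=\lim_t\int\theta\wedge R_t=\lim_t\,(J^1_t+c_fJ^0_t).$$
The last step uses the $\mathbb S$-invariance of $\theta$. By Lemma 4.3, $J_t^0$ tends to $J^0=2^{4k-4}\pi^{-1}(f,h)$. Hence $J^1=\lim J^1_t$ also exists, and
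$$\langle W,Z_f\rangle=\Big[(\widehat P|\mathcal Z_f)+\tfrac12J^1\Big]+\tfrac12c_fJ^0.\tag{6.1}$$

*Scaling.* Now pass to the second system. By (4.2), and because $\deg\phi=2^{2k-1}$,
$$\int\theta'\wedge(1-\chi_t)\,r^eg_f=2^{-k}\cdot2^{-(k-1+e)}\cdot2^{2k-1}\,J^e_{2t}=2^{-e}J^e_{2t}.$$
So $J^0$ is unchanged and $J^1$ is halved.

On each interior $V(\sigma)$ of relative dimension $k-1$, the map $\phi$ is defined over $\mathbb Z$ and has degree $2^{k-1}$. By (T3), there is an isometry $\phi^*\widehat L_\rho\cong(\widehat L'_\rho)^{\otimes2}$ on $V(\sigma)$, defined over $\mathbb Z$. The projection formula gives
$$2^k(\widehat P'|V(\sigma))=2^{k-1}(\widehat P|V(\sigma)).$$
So $(\widehat P|\mathcal Z_f)$ is halved as well.

Thus the change of metrics halves the bracket in (6.1) and preserves the last term. By Lemma 3.1(2) it preserves the left side. Hence the bracket is zero. ∎

## 7. Tautological classes: proof of Theorem B

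Put $n=2a=2k-4$. Let $M=\overline{\mathcal M}_{2,(0^+)^n}$ be Hassett's space of curves with $n$ points of minimal weight. The reduction morphism $\mathrm{red}:\overline{\mathcal M}_{2,n}\to M$ is a composition of blowups [Ki, §3], so $\mathrm{red}_*\mathrm{red}^*=\mathrm{id}$. Over $\mathcal M_2$, the space $M$ is the $n$-fold fibre power of the universal curve.

On the compact type locus $M^{ct}$ there is the Abel–Jacobi morphism
$$(C,p_1,q_1,\dots,p_a,q_a)\longmapsto\big(\operatorname{Jac}C,\ p_1-q_1,\dots,p_a-q_a\big)\in\mathcal X.$$
It has degree $2^a$, since the difference map $C\times C\to\operatorname{Jac}C$ has degree two.

Resolve its indeterminacy over $\mathbb Q$. We obtain a smooth proper stack $\widetilde M$ with morphisms
$$M\xleftarrow{\ \varpi\ }\widetilde M\xrightarrow{\ \alpha\ }\overline{\mathcal X}_{\mathbb Q}$$
over $\mathcal A_2^*$, where $\varpi$ is an isomorphism over $M^{ct}$. Define
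$$T_f=\mathrm{red}^*\varpi_*\alpha^*Z_f,\qquad W_f=\alpha_*\varpi^*\mathrm{red}_*T_f.\tag{7.1}$$
We use refined pullbacks, so all these classes are supported over the zero-dimensional cusp. The class $T_f$ is homologically trivial because $Z_f$ is.

The fibre of $\overline{\mathcal M}_{2,n}$ over that cusp is the image of the gluing map from $\overline{\mathcal M}_{0,n+4}$. By Keel's theorem [Ke], its Chow groups are spanned by strata. So $T_f$ is a combination of strata with all vertices of genus zero. Likewise $W_f\in CH_{k-1}(B)_{\mathbb R}$ is represented by a toric cycle.

By (4.3), $[Z_f]_N$ is represented by a form $\omega_{f,c}$ with compact support in $N\cap X$. The form $\alpha^*\omega_{f,c}$ has compact support over $M^{ct}$, where $\varpi$ is an isomorphism. So $\varpi^*\varpi_*$ fixes its class in $H_c^{2k}(\alpha^{-1}N)$. It follows that
$$[W_f]_N=2^a\,[Z_f]_N.$$
Theorem 6.1 and Lemma 3.1(3) now give
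$$\langle Z_f,W_h\rangle=-2^a\cdot\frac{3\cdot2^{4k-4}}{\pi k}\,\frac{L'(f,k)}{L(f,k+1)}\,(f,h).\tag{7.2}$$

Suppose that $\sum_h\lambda_hT_h=0$ in the Chow group. Then $\sum_h\lambda_hW_h$ is rationally trivial on $\overline{\mathcal X}_{\mathbb Q}$. Pair it with $Z_f$, and use Lemma 3.1(1) and the orthogonality of eigenforms. We get $\lambda_fL'(f,k)=0$ for every $f$. This proves the linear independence.

Finally, let $F=\Delta E_6E_4^{(k-9)/2}$, a cusp form of weight $2k$. The function $E_6(iy)$ is increasing and vanishes at $y=1$, so $F(iy)>0$ for $y>1$. From
$$(2\pi)^{-s}\Gamma(s)L(F,s)=\int_1^\infty F(iy)\,(y^s-y^{2k-s})\,\frac{dy}y$$
we obtain
$$(2\pi)^{-k}\Gamma(k)L'(F,k)=2\int_1^\infty F(iy)\,y^{k-1}\log y\,dy>0.$$
So some eigenform has $L'(f,k)\ne0$. ∎

## 8. The class $\mathsf Q$: proof of Theorem A

Let $k=9$ and $f=\Delta E_6$. Write $\overline{\mathcal M}=\overline{\mathcal M}_{2,14}$ and $\Delta_0=\overline{\mathcal M}\smallsetminus\mathcal M^{ct}_{2,14}$. The class $\mathsf Q$ is a combination of strata contained in $\Delta_0$. We use two facts from [CK+, Theorem 1.2 and §1.5]: its class in $H_{16}(\overline{\mathcal M})$ is zero, and its class in $H_{16}(\Delta_0)$ is nonzero.

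**Lemma 8.1.**

1. *$\operatorname{gr}^W_{18}H^{17}(\mathcal M^{ct}_{2,14})$ is an irreducible representation of $S_{14}$.*
2. *$H^{9,8}(\overline{\mathcal M})=0$.*

*Proof.* By [P3, Theorem 2.1],
$$H^{17}(\mathcal M^{ct}_{2,14})\cong\bigoplus_{p+q=17}H^p(\mathcal A_2,A^q)\oplus H^p(\operatorname{Sym}^2\mathcal M_{1,1},B^q).$$
Here $A^q$ and $B^q$ are sums of Tate twists of symplectic local systems, pure of weight $q$. The element $-1$ kills the terms with $q$ odd, so $p$ is odd.

Over a smooth curve $C$, the fibre of $A^\bullet$ is the cohomology of the Fulton–MacPherson blowup of $C^{14}$. So $\mathbb V_{l,m}$ occurs only for $l+m\le14$, and $\mathbb V_{7,7}$ occurs only in $H^1(C)^{\otimes14}$. By Weyl's construction, its multiplicity space is the irreducible representation $(2^7)$.

(1) The odd cohomology on $\operatorname{Sym}^2\mathcal M_{1,1}$ comes from the groups $H^1(\mathcal M_{1,1},\mathbb V_j)$ with $j>0$. Their weights are $j+1$ and $2j+2$, never $j+2$. So they do not contribute.

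On $\mathcal A_2$ we use [P2, Theorem 2.1]. Odd cohomology occurs only in degree 3. We need the weight $l+m+4$ part of $H^3(\mathcal A_2,\mathbb V_{l,m})$, which is dual to the weight $l+m+2$ part of $H^3_c$. By that theorem, this part vanishes unless $l=m$. For $l=m$, its dimension is the number of level one cusp eigenforms of weight $2l+4$ with vanishing central value.

For $l\le7$ the candidates are $\Delta$, $\Delta E_4$ and $\Delta E_6$. The first two are positive on the imaginary axis, so their central values are nonzero. Only $\mathbb V_{7,7}$ contributes, and it contributes once.

(2) The sequence
$$H^{15}(\overline{\mathcal M}_{1,16})(-1)\to H^{17}(\overline{\mathcal M})\to W_{17}H^{17}(\mathcal M^{ct}_{2,14})$$
is exact. The Hodge types $(p,q)$ on the left come from elliptic cusp forms, so $|p-q|\ge11$ [Ki]. The same holds for the pure contribution of $\operatorname{Sym}^2\mathcal M_{1,1}$.

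The pure part of $H^3(\mathcal A_2,\mathbb V_{l,m})$ has Hodge degrees in $\{0,m+1,l+2,l+m+3\}$ [P2, §2]. So $|p-q|=1$ forces $l=m$. For $l=m\le7$, the pure part comes from scalar Siegel cusp forms of weight $l+3\le10$. The only one is Igusa's $\chi_{10}$, a Saito–Kurokawa lift. It contributes only the types $(17,0)$ and $(0,17)$. ∎

**Lemma 8.2.** *A combination of strata in $\Delta_0$ that vanishes in $H_{16}(\Delta_0)$ vanishes in $CH_8(\overline{\mathcal M})$.*

*Proof.* Let $Y_0=\overline{\mathcal M}_{1,16}\to\Delta_0$ be the gluing map, and let $Y_\bullet$ be its Čech nerve. Each $Y_j$ is a disjoint union of products of moduli spaces of stable curves, of total genus at most one. By cohomological descent and weights [D], the sequence
$$H_{16}(Y_1)\xrightarrow{\,p_{1*}-p_{2*}\,}H_{16}(Y_0)\longrightarrow H_{16}(\Delta_0)$$
is exact.

By [Ke] and [P1], the even homology of $Y_1$ is spanned by strata, and $R^*(Y_0)$ injects into cohomology. Lift the given combination to a combination of strata on $Y_0$. It equals $(p_{1*}-p_{2*})y$ in homology, for some combination of strata $y$. So the same equality holds in Chow, and the pushforward to $\overline{\mathcal M}$ is zero. ∎

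*Proof of Theorem A.* Let $K$ be the lowest weight part of the kernel of $H_{16}(\Delta_0)\to H_{16}(\overline{\mathcal M})$. By the localization sequence, $K$ is a quotient of $\operatorname{gr}^W_{18}H^{17}(\mathcal M^{ct}_{2,14})$, up to a Tate twist. It contains the nonzero class of $\mathsf Q$. By Lemma 8.1(1), this class generates $K$ under $S_{14}$.

The class of $T_f$ lies in $K_{\mathbb R}$. So Lemma 8.2 gives
$$T_f=x\cdot\mathsf Q\quad\text{in }CH^9(\overline{\mathcal M})_{\mathbb R},\qquad\text{for some }x\in\mathbb R[S_{14}].$$
By Theorem B we have $T_f\ne0$. Hence $\mathsf Q\ne0$.

Suppose now that $\mathsf Q$ is algebraically trivial. By specialization this holds over $\overline{\mathbb Q}$. Then $T_f$ is a real combination of cycles $\Gamma_{0*}D$, where $D$ is a divisor of degree zero on a curve $C$ and $\Gamma_0\in CH^9(C\times\overline{\mathcal M})$.

Let $\Gamma$ be the composite of $\Gamma_0$ with the correspondence $\alpha_*\varpi^*\mathrm{red}_*$. By (7.1), $W_f$ is the corresponding combination of the cycles $\Gamma_*D$, and $\Gamma^*Z_f=\Gamma_0^*T_f$.

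On homologically trivial cycles, $\Gamma_0^*$ factors through the Abel–Jacobi map, followed by the morphism of intermediate Jacobians induced by
$$H^{17}(\overline{\mathcal M})(8)\to H^1(C).$$
This morphism of Hodge structures is zero by Lemma 8.1(2). Hence $\Gamma^*Z_f=0$ in $\operatorname{Pic}(C)_{\mathbb R}$.

Lemma 3.1(4) now gives $\langle Z_f,W_f\rangle=0$. This contradicts (7.2), because $L'(f,9)\ne0$. ∎
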